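# Trees and outerplanar graphs have straight-line drawings of linear area

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex outerplanar graph has an outerplanar straight-line drawing on an $O(\sqrt n)\times O(\sqrt n)$ grid. In particular, every tree can be drawn in linear area, whatever its degrees, and even if the order of the edges around each vertex is prescribed. We also determine, up to constant factors, all grids that can hold a given tree: the only obstructions are its size and its pathwidth.

## 1. Introduction

All drawings in this paper are planar, with straight edges. A $W\times H$ grid is the set $\{1,\dots,W\}\times\{1,\dots,H\}$, and its area is $WH$.

The worst-case area needed to draw a tree, or more generally an outerplanar graph, is a long-standing open problem [4, 7]. The known lower bound is the trivial $\Omega(n)$. The best previous upper bounds are as follows.

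| Class | Area | Source |
|---|---|---|
| Trees | $n\,2^{O(\sqrt{\log\log n\,\log\log\log n})}$ | Chan [4] |
| Trees, order-preserving | $O(n\log n)$ | Garg and Rusu [10] |
| Binary trees, order-preserving | $n\,2^{O(\log^* n)}$ | Chan [4] |
| Outerplanar graphs | $O(n\,2^{\sqrt{2\log n}}\sqrt{\log n})$ | Frati, Patrignani and Roselli [9] |

Even with bends allowed, the best bound for outerplanar graphs was Biedl's $O(n\log n)$ [2]. Linear area was known for special classes, such as unordered binary trees [11] and balanced outerplanar graphs [6].

We replace every entry of the table by the optimal $O(n)$. The *lattice width* $\omega(U)$ of a convex set $U$ is the minimum length of $\varphi(U)$ over all nonzero integer linear forms $\varphi$.

**Theorem 1.** For every $\delta>0$ there is a constant $C$ with the following property. Let $U\subset\mathbb R^2$ be a bounded open convex set with area at least $Cn$ and lattice width at least $Cn^\delta$. Then every $n$-vertex outerplanar graph has an outerplanar straight-line drawing with vertices in $U\cap\mathbb Z^2$. For a tree, the cyclic order of the edges at each vertex may be prescribed.

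Thus an $O(\sqrt n)\times O(\sqrt n)$ grid suffices, as does any grid with $WH\ge Cn$ and $\min(W,H)\ge Cn^\delta$. For unordered trees we also handle narrower grids. Write $\operatorname{pw}$ for pathwidth.

**Theorem 2.** There is an absolute constant $C$ such that every tree $T$ with $n\ge2$ vertices can be drawn on every $W\times H$ grid with
$$WH\ge Cn\qquad\text{and}\qquad \min(W,H)\ge C\operatorname{pw}(T).$$

Both conditions are necessary with $C=1$. The first is obvious, and the second is due to Felsner, Liotta and Wismath [8].

Biedl and Mondal [3] proved that it is NP-hard to decide whether a tree has a strictly upward drawing on a given grid. They asked about drawings that need not be upward, and about constant-factor approximation of the area. For such drawings, the minimum area is always $\Theta(n)$. Moreover, the numbers $n$ and $\operatorname{pw}(T)$ either certify that $T$ does not fit on a $W\times H$ grid or guarantee that it fits on a $CW\times CH$ grid.

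Our drawings are not upward; strictly upward drawings can require $\Omega(n\log n)$ area [5]. We do not optimize constants or analyze running time.

**Outline.** Each subgraph receives an interval of directions and is drawn in the corresponding wedge. We measure an interval by counting only directions that are poorly approximated by short lattice vectors. This ensures that every wedge has large lattice width, and it lets us subdivide wedges with almost no loss.

The difficulty is that a long chain of triangles climbs too high in its wedge. We bring it back down with a *bridge*, a short stretch of the chain that passes over what has already been drawn. The bridge uses area inefficiently, but we can choose it to contain a polynomially small fraction of the graph. The losses at successive scales then form a convergent series.

Disjoint direction intervals are familiar from monotone drawings [1]. The use of lattice structure inside thin sectors is due to Chan [4]. Lemma 4 is an elementary planar form of the quantitative nondivergence argument of Kleinbock and Margulis [12]. The proof of Theorem 1 is self-contained.

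## 2. Lattice geometry

It suffices to treat $0<\delta\le 1/4$. Fix such a $\delta$. Throughout, $M$ is a power of two.

A *region* is a nonempty bounded open convex set $U$, and $|U|$ is its area. For $z\in\mathbb Z^2\setminus\{0\}$, let
$$\lambda_z(U)=\sup\{s:\ p,\ p+sz\in U\text{ for some }p\},$$
and let $\omega_z(U)$ be the length of $\{\det(z,p):p\in U\}$. Convexity gives $\lambda_z\omega_z/2\le |U|\le\lambda_z\omega_z$. Put
$$\lambda(U)=\max_z\lambda_z(U),\qquad w(U)=|U|/\lambda(U).$$
Then $w(U)\le\omega(U)\le2w(U)$. Also, $w$ is translation invariant and $w(sU)=s\,w(U)$ for $s>0$. Define the *room* of $U$ at scale $M$ by
$$r_M(U)=\min\{|U|/M,\ w(U)/M^\delta\}.$$

**Lemma 3.** Let $U'\subseteq U$ be regions.

1. $r_M(U')\ge (|U'|/|U|)\,r_M(U)$ and $r_M(U)\ge r_M(U')/2$.
2. If $w(U)>4$, then $U$ contains an integer point.
3. For each $u\in\overline U$, the region $U$ contains an open triangle with corner $u$ and area at least $|U|/8$.

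*Proof.* (1) Use $\lambda(U')\le\lambda(U)$ and $w(U')\le\omega(U')\le\omega(U)\le2w(U)$.

(2) A set of area greater than 1 has two points that are congruent modulo $\mathbb Z^2$. Scaling gives $\lambda(U)\ge\sqrt{|U|}$, so $\lambda(U)\ge w(U)>4$. After a unimodular map, $\lambda(U)$ is attained by $z=(1,0)$. Then $U$ has a horizontal chord longer than 4. Its height exceeds 4, so it also has a point at vertical distance greater than 2 from that chord. The triangle they span meets some integer row in a segment longer than 2.

(3) Choose $a,b\in\overline U$ maximizing the area of $uab$. By maximality, $U\subseteq u+[-1,1](a-u)+[-1,1](b-u)$. ∎

By *coordinates* we mean any area-preserving linear coordinates $(x,y)$. The lattice $\mathbb Z^2$, and hence $w$ and $r_M$, always refer to the original plane. *Direction* $t$ means the vector $(t,1)$. For a bounded open interval $I$, set
$$\operatorname{Cone}(I)=\{s(t,1):t\in I,\ s>0\},\qquad \Delta(I,h)=\operatorname{Cone}(I)\cap\{y<h\}.$$
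The triangle $\Delta(I,h)$ has area $|I|h^2/2$.

**Lemma 4.** There is $c=c(\delta)>0$ such that the following holds in any coordinates. If $w(\Delta(I,1))\ge M^\delta$, then there is a measurable $E\subseteq I$ with $|E|\ge|I|/2$ such that
$$w(\Delta(J,1))\ge c\min\{|J|,|J|^\delta\}\quad\text{for every interval $J$ that meets $E$ and has $|J|\le M$.}\tag{1}$$

*Proof.* Let $\kappa\le1/4$ be a small positive constant. For $a\in\{1,2,4,\dots,M\}$ put
$$\alpha=\kappa a^\delta,\qquad \beta=\kappa a^{\delta-1},\qquad \rho=\min\{1/(2\beta),\,M^\delta/2\}.$$
Note that $\rho\ge2\alpha$. Call $t\in I$ *$a$-bad* if some nonzero lattice vector $z=(x,y)$ has $|y|<\beta$ and $|x-ty|<\alpha$. We may take $z$ to be primitive.

For each primitive $z$ with $|y|<\beta$, taken up to sign, let
$$B_z=\{t\in I:|x-ty|<\alpha\},\qquad B_z^*=\{t\in I:|x-ty|<\rho\}.$$
The sets $B_z^*$ are pairwise disjoint, since a common point $t$ of $B_z^*$ and $B_{z'}^*$ would give
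$$|\det(z,z')|=|(x-ty)y'-(x'-ty')y|<2\rho\beta\le1.$$
Furthermore, $\sup_{t\in I}|x-ty|\ge\omega_z(\Delta(I,1))/2\ge\rho$. So if $B_z\neq\emptyset$, then $y\ne0$, and
$$|B_z|\le2\alpha/|y|,\qquad |B_z^*|\ge(\rho-\alpha)/|y|\ge\rho/(2|y|).$$
Hence the $a$-bad points have measure at most
$$\frac{4\alpha}{\rho}|I|\le 8\big(\kappa^2a^{2\delta-1}+\kappa(a/M)^\delta\big)|I|.$$
Summing over $a$ gives two geometric series. For small $\kappa=\kappa(\delta)$ their total is at most $|I|/2$. Let $E$ be the set of points of $I$ that are not $a$-bad for any $a$.

Suppose $t\in J\cap E$ and $|J|\le M$. Let $a$ be the least power of two with $a\ge\max\{1,|J|\}$. If $p$ and $p+sz$ lie in $\Delta(J,1)$, with $s>0$ and $z=(x,y)$ a nonzero lattice vector, then $s|y|<1$ and $s|x-ty|<a$. Since $t$ is not $a$-bad, $s<a^{1-\delta}/\kappa$. Thus $w(\Delta(J,1))\ge\kappa|J|a^{\delta-1}/2$, which gives (1) with $c=\kappa/4$. ∎

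An *$M$-frame* is a choice of coordinates together with a measurable set $E$ satisfying (1). In a frame we write $\mu(I)=|E\cap I|$. An $M$-frame is also an $M'$-frame for every $M'\le M$. An interval can be split into consecutive open intervals of prescribed $\mu$-measures.

## 3. The inductive statement

### Constants

Put
$$\varepsilon=\delta^2/8,\quad \sigma=(1-2^{-\delta})/2,\quad C_0=3000,\quad C_1=C_0/\sigma^3,\quad C_2=216C_1,\quad C_3=8C_2.$$
For an integer $j_0$ and all $j\ge0$, define
$$\eta_j=2^{-\varepsilon\max(j,j_0)},\qquad \ell_j=2^{\lceil\delta j/2\rceil},\qquad \theta_j=\eta_j/(6\ell_j).$$
Set $K_j=3$ for $j\le j_0$, and $K_{j+1}=K_j+25\eta_j$ for $j\ge j_0$. The sequence $K_j+\eta_j$ is nondecreasing.

Since $3\varepsilon<\delta/2$ and $(1+\delta)\varepsilon<\delta^2/2$, we can fix $j_0$ so large that $K_j\le4$ for all $j$ and
$$\eta_j^3\ell_j/2\ge C_3,\qquad c\,\eta_j^{1+\delta}\ell_j^\delta\ge C_3\qquad\text{for all }j\ge j_0.\tag{2}$$
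In particular, $\eta_j\le1/25$.

We draw on a finer grid $\Gamma=\frac1N\mathbb Z^2$ and rescale at the end. Choose the integer $N=N(\delta)$ so that, in every $2^j$-frame,
$$\mu(I)\ge\theta_j2^j\ \Longrightarrow\ \Delta(I,\theta_j)\cap\Gamma\ne\emptyset,\tag{3}$$
$$\mu(I)\ge1\ \Longrightarrow\ \Delta(I,2^{-j_0})\cap\Gamma\ne\emptyset.\tag{4}$$

To see that $N$ exists, take in (3) a subinterval $J\subseteq I$ of length $\theta_j2^j$ that meets $E$. Then
$$w(\Delta(J,\theta_j))\ge c\,\theta_j\min\{\theta_j2^j,(\theta_j2^j)^\delta\}.$$
The right side tends to infinity with $j$, because $(1+\delta)(\varepsilon+\delta/2)<\delta$. It therefore has a positive infimum. By Lemma 3(2), it suffices to make $4/N$ smaller than both this infimum and $c\,2^{-j_0}$.

### Pieces

A *polygon* $P$ is either a single edge or an abstract triangulated disk with all its vertices on the boundary. Write $|P|$ for its number of triangles. Every outerplanar graph with $n\ge2$ vertices is a subgraph of a polygon with $n-2$ triangles.

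A *drawing* of $P$ is an injective map into the plane that is affine on each triangle and edge and sends vertices to $\Gamma$. We identify $P$ with its image.

A *piece* is a polygon with two designated boundary edges, its *base* and its *exit*. They are distinct unless the polygon is a single edge. When an exit is irrelevant, we choose it arbitrarily. We use three constructions.

- A *concatenation* $P\circ P'$ glues the exit of $P$ to the base of $P'$.
- A *join* $[P',P'']$ is a triangle with the bases of $P'$ and $P''$ glued to two of its sides. Its base is the third side, and its exit is that of $P''$. Every piece that has a triangle is a join.
- A *fan* is a piece whose base $pq_0$ and exit $pq_k$ are distinct and share a vertex $p$, the *pivot*. Let $q_0,\dots,q_k$ be the neighbors of $p$ in order. The fan consists of the triangles $pq_{i-1}q_i$, with an arbitrary polygon $Q_i$ glued along each edge $q_{i-1}q_i$.

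Every piece is a concatenation of zero or more fans in which consecutive pivots differ. Indeed, follow the path in the dual tree from the base to the exit. Each triangle on it is entered and left through two sides that share a vertex. Cut the piece wherever this vertex changes. We call the result the *fan decomposition*.

### Ports and types

A *port* is a pair $(e,I)$, where $e$ is a segment with endpoints in $\Gamma$ that is parallel to no direction in the interval $I$. Its *wedge* is
$$R(e,I)=e+\operatorname{Cone}(I).$$
The wedge is open and convex, and it lies strictly on one side of the line through $e$. The *left* endpoint of $e$ is the one with smaller $x-ty$. This does not depend on $t\in I$. Write $\operatorname{top}(X)$ for the largest $y$-coordinate in $X$.

In a given frame, a piece $P$ has *type* $(a,h,d)$ if the following holds. For every port $(e,I)$ with $\mu(I)>a$, and for either identification of the base with $e$, there are a drawing of $P$ with exit $f$ and an interval $J\subseteq I$ such that:

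- $P\setminus e\subseteq R(e,I)$;
- $(f,J)$ is a port, $R(f,J)$ is disjoint from $P$, and $\mu(J)\ge\mu(I)-a$;
- $\operatorname{top}(P)\le\operatorname{top}(e)+h$ and $\operatorname{top}(f)\le\operatorname{top}(e)+d$.

Automatically $R(f,J)\subseteq R(e,I)$. A type remains valid if its entries are increased, and a single edge has type $(0,0,0)$.

**Concatenation rule.** If $P$ and $P'$ have types $(a,h,d)$ and $(a',h',d')$, then $P\circ P'$ has type
$$(a+a',\ \max\{h,d+h'\},\ d+d').$$
To see this, draw $P'$ from the exit port of $P$.

We will also use the following immediate fact.

**(O)** If $\operatorname{Cone}(I)$ lies in the open convex cone spanned by independent vectors $q-p$ and $q'-p$, then no direction in $I$ is parallel to $qq'$. Moreover, $R(qq',I)$ lies in the open angle $qpq'$, strictly beyond $qq'$.

**Join rule.** Suppose $b>0$, and $\Delta(B,s)$ meets $\Gamma$ whenever $\mu(B)\ge b$. If $P'$ and $P''$ have types $(a',h,h)$ and $(a'',h,h)$, then $[P',P'']$ has type
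$$(a'+a''+2b,\ h+s,\ h+s).$$

*Proof.* Split $I$ into consecutive intervals $I',B,I''$ with $\mu(I')=a'+b$ and $\mu(B)=b$. Put $I'$ on the left if $P'$ contains the left endpoint $p$ of $e$, and on the right otherwise. Place the third vertex of the triangle at $p+z$, where $z\in\Gamma\cap\Delta(B,s)$.

The two new sides form ports with $I'$ and $I''$. The left wedge lies strictly left of the line $p+\mathbb Rz$. By (O), the right wedge lies strictly right of that line and beyond the triangle. So the triangle and the two wedges are pairwise disjoint, and both wedges lie in $R(e,I)$. Draw $P'$ and $P''$ in them. ∎

The core of the paper is the following statement.

**Proposition 5.** For every $j\ge0$:

$(A_j)$ In every $2^j$-frame, every piece with $m\le2^j$ triangles has type $(K_jm,K_j,K_j)$.

For $j\le j_0$, use (4) and the join rule with $b=1$ and $s=2^{-j_0}$. Induction on $m$ gives type $(2m,ms,ms)$, and hence $(A_j)$. The next two sections prove the inductive step.

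## 4. Consequences of the inductive hypothesis

Throughout this section, assume $(A_0),\dots,(A_j)$ and put $M=2^j$.

**Lemma 6 (fans).** In an $M$-frame, every fan with $m\le M$ triangles has type
$$\big((K_j+\eta_j)m+\theta_jM,\ \ K_j+\eta_j,\ \ \theta_j\big).$$
The drawing lies in the closed convex angle between its base and its exit.

*Proof.* By symmetry, assume the pivot $p$ is the left endpoint of $e$. For $1\le i\le k$, put $n_i=|Q_i|+1$ and $j_i=\lceil\log_2n_i\rceil$. Then $\sum n_i=m$ and $j_i\le j$. Put $j_{k+1}=j$, and let $b_i=\theta_{j_i}2^{j_i}$ for $1\le i\le k+1$. For $i\le k$ we have $2b_i\le\eta_{j_i}n_i$.

Split $I$ from right to left into $I_1,B_1,\dots,I_k,B_k,J$, where
$$\mu(I_i)=K_{j_i}n_i,\qquad \mu(B_i)=b_i+b_{i+1}.$$
The measure outside $J$ is at most
$$\sum_{i\le k}(K_{j_i}+\eta_{j_i})n_i+b_{k+1}\le(K_j+\eta_j)m+\theta_jM.$$
By (3), we can choose grid points
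$$q_i\in p+\Delta\big(B_i,\min\{\theta_{j_i},\theta_{j_{i+1}}\}\big)\qquad(1\le i\le k).$$
The rays $pq_0,\dots,pq_k$ occur in this angular order and span less than $\pi$.

By (O), each $(q_{i-1}q_i,I_i)$ is a port whose wedge lies in the open angle $q_{i-1}pq_i$, beyond the triangle $pq_{i-1}q_i$. These wedges are pairwise disjoint and lie in $R(e,I)$. Draw $Q_i$ in the $i$th wedge using $(A_{j_i})$. Then
$$\operatorname{top}(Q_i)\le\operatorname{top}(e)+\theta_{j_i}+K_{j_i}\le\operatorname{top}(e)+K_j+\eta_j.$$
Finally, $R(pq_k,J)$ lies strictly left of the line $pq_k$, so it misses the drawing. Also $\operatorname{top}(pq_k)\le\operatorname{top}(e)+\theta_j$. ∎

The next lemma gives drawings in arbitrary regions, at the price of a constant factor in area.

**Lemma 7 (regions).** Let $U$ be a region and let $|P|\le M$. All prescribed points below belong to $\Gamma$.

**(a)** Suppose $r_M(U)\ge C_0$. Then $P$ can be drawn with a given vertex $u$ at a given point of $\overline U$ and with $P\setminus\{u\}\subseteq U$. The drawing lies in the closed convex angle between the boundary edges at $u$. We may prescribe which of these edges is the clockwise one.

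**(b)** Suppose $r_M(U)\ge C_1$ and $e\subseteq\partial U$ is a segment. Then $P$ can be drawn with a given boundary edge on $e$, under either identification, and with $P\setminus e\subseteq U$.

**(c)** Suppose $P$ is a fan and $pq,pq'\subseteq\partial U$ are noncollinear segments. Suppose the part of $U$ strictly beyond $qq'$ has room at least $C_2$. Then $P$ can be drawn with base $pq$, exit $pq'$, and everything else in $U$.

**(d)** Suppose $P$ is a concatenation of two fans with different pivots. Let $e,f\subseteq\partial U$ be opposite sides of a strictly convex quadrilateral. Call the parts of $U$ strictly beyond its other two sides the *caps*, and suppose both have room at least $C_2$. Then $P$ can be drawn with base $e$, under either identification, with exit $f$, and with everything else in $U$.

*Proof.* **(a)** Take the triangle from Lemma 3(3), and choose coordinates in which it is $u+\Delta(I,6)$. By Lemma 3(1), $r_M(\Delta(I,1))\ge C_0/288>8$. Lemma 4 gives an $M$-frame with $\mu(I)\ge8M$.

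Split off an interval $I_0$ of measure $M$ at either end of $I$. By (3), we can place a boundary neighbor $v$ of $u$ in $u+\Delta(I_0,\theta_j)$. If $P$ is a single edge, we are done. Otherwise view $P$ as a fan with pivot $u$ and base $uv$, and apply Lemma 6 with the rest of $I$. This uses measure less than $5M$ and total height at most $\theta_j+K_j+\eta_j<6$. The choice of end determines the orientation.

**(b)** We use induction on $j$; a single edge needs no work. Let $e=uv$, and let $uva$ be the triangle on $e$. Let $P_u$ and $P_v$ be the polygons attached along $ua$ and $va$. By symmetry, assume $|P_v|\le(M-1)/2$.

A ray from $u$ cuts off a sector $S\subset U$ of area $\sigma|U|$ on the side away from $v$. The region $u+\sigma(S-u)$ has area $\sigma^3|U|$, and hence room at least $C_0$. Draw $P_u$ there by (a), with $ua$ as the extreme edge facing $v$. Since $a\in u+\sigma(U-u)$, the triangle $uva$ has area at most $\sigma|U|$.

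Let $U'$ be the part of $U$ strictly on $v$'s side of the line $ua$ and strictly beyond $av$. It is convex, misses everything drawn so far, and has $av$ on its boundary. Also $|U'|\ge(1-2\sigma)|U|=2^{-\delta}|U|$. If $j=0$, then $P_v$ is a single edge and we are done. Otherwise
$$r_{M/2}(U')\ge2^\delta r_M(U')\ge C_1,$$
so $P_v$ can be drawn in $U'$ by induction.

**(c)** Use the notation for fans, with $q_0=q$ and $q_k=q'$. If $k=1$, draw $Q_1$ beyond $qq'$ by (b).

Suppose $k\ge2$. We have $r_M(U)\ge C_2/2$. Split $U$ into three sectors of equal area by rays from $p$. Shrink the middle sector by a factor of 6 about $p$. The result has room at least $C_2/216\ge C_0$. By (a), draw there the subpolygon between $pq_1$ and $pq_{k-1}$, with $pq_1$ facing $q$.

The triangle $pqq_1$ has area at most $|U|/6$. Hence the part of $U$ in the open angle $qpq_1$ and beyond $qq_1$ has area at least $|U|/6$. Its room is at least $C_2/12\ge C_1$, so $Q_1$ can be drawn there by (b). Draw $Q_k$ symmetrically.

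**(d)** The first pivot is an endpoint of $e$. Put the second pivot at the opposite corner of the quadrilateral. The diagonal between them splits $U$ into two regions, each containing one cap. Apply (c) to both. ∎

**Lemma 8 (bridge).** Let $(f,J)$ and $(g,J')$ be ports with $f\cap g=\emptyset$. Suppose their wedges lie strictly left and strictly right, respectively, of some nonhorizontal line. Let $\eta>0$ and $Y$ satisfy
$$\operatorname{top}(f),\operatorname{top}(g)\le Y-10\eta,\qquad r_M(\Delta(J,\eta)),\ r_M(\Delta(J',\eta))\ge C_3.$$
Let $S$ be the convex hull of the parts of the two wedges in the slab $Y<y<Y+3\eta$.

Let $P$ be a concatenation of six fans in which consecutive pivots differ, with $|P|\le M$. Then $P$ can be drawn with base $f$, under either identification, with exit $g$, and with everything else in
$$\big(R(f,J)\cup S\cup R(g,J')\big)\cap\{y<Y+3\eta\}.$$

*Proof.* We construct three regions: one going up the first wedge, one crossing the slab, and one going down the second wedge.

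Let $p$ and $q$ be the left and right endpoints of $f$, and write $J=(t-\rho,t+\rho)$. Use the affine coordinates
$$X=\frac{(x-x_q)-t(y-y_q)}{\rho\eta},\qquad Z=\frac{y-Y}{\eta}.$$
Then $X(p)<X(q)=0$ and $Z(p),Z(q)\le-10$. As a set of vectors, $\Delta(J,\eta)$ becomes $D=\{|X|<Z<1\}$. The wedge $R(f,J)$ contains $(-10,10)\times[0,3]$.

We have $w(D/10)>4$. By Lemma 3(2), there are grid points $a_1$ and $a_2$ within $1/10$, in each coordinate, of $(2,1)$ and $(1,2)$ respectively. The line $L$ through them meets $Z=0$ at some $X\in(2,4)$, and meets $Z=3$ at some $X\in(-1,1)$.

Let $U_1$ be the part of $R(f,J)$ strictly left of $L$ and below $Z=3$. The segments $f$ and $a_1a_2$ lie on $\partial U_1$, and neither meets the line through the other. Thus $p,q,a_1,a_2$ form a strictly convex quadrilateral, in this order. Its caps contain the following sets.

- The cap beyond $qa_1$ contains $q+(D\cap\{X>Z/2\})$, because $dX/dZ<1/2$ along $qa_1$.
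- The cap beyond $pa_2$ contains $p+(D\cap\{X<0\})$, because $dX/dZ>0$ along $pa_2$.

Each of these sets is a translate of a convex subset of $D$ with at least a quarter of its area. By Lemma 3(1), both caps have room at least $C_3/8=C_2$.

Make the mirror-image construction in $R(g,J')$. It gives grid points $b_1,b_2$ on a line $L'$, and a region $U_3$ to the right of $L'$ with $b_1b_2$ and $g$ on its boundary.

Let $U_2\subseteq S$ be the open trapezoid between $L$ and $L'$ in the slab $0<Z<3$. It contains $(4,10)\times(0,3)$. The segments $a_1a_2$ and $b_1b_2$ lie on its left and right sides, within $0.9\le Z\le2.1$. Hence its lower and upper caps each contain a translate of $D/2$, and so have room at least $C_2$.

The regions $U_1,U_2,U_3$ and the segments $f,a_1a_2,b_1b_2,g$ are pairwise disjoint. Apply Lemma 7(d) in $U_1$, then in $U_2$, then in $U_3$, using two fans each time. ∎

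## 5. The inductive step

Let $j\ge j_0$ and assume $(A_0),\dots,(A_j)$. Put $M=2^j$, and drop the subscript $j$ from $K,\eta,\ell,\theta$. We first show that, at a small extra cost, the exit of a piece can be kept low.

**Lemma 9.** In an $M$-frame, every piece $P$ with $m\le M$ triangles has type
$$\big((K+\eta)m+4\eta M,\ \ K+13\eta,\ \ 2\eta\big).$$

*Proof.* Recall that $6\ell\theta=\eta$. By Lemma 6, a concatenation of at most $6\ell$ fans with $m'\le M$ triangles in total has type
$$\big((K+\eta)m'+\eta M,\ K+2\eta,\ \eta\big).\tag{5}$$
So assume that the fan decomposition of $P$ has more than $6\ell$ fans.

Divide the last $6\ell$ fans into $\ell$ consecutive blocks of six. Some block $B$ has at most $M'=M/\ell$ triangles. Write $P=P^-\circ B\circ P^+$. Since (5) applies to $P^+$, it suffices to show that $P^-\circ B$ has type
$$\big(K|P^-|+3\eta M,\ K+13\eta,\ \eta\big).\tag{6}$$

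Take a port $(e,I)$ with $\mu(I)>K|P^-|+3\eta M$. Split $I$ from left to right into $I^-,I_1,I_2,I^+$, where
$$\mu(I^-)=K|P^-|+\eta M,\qquad \mu(I_1)=\mu(I_2)=\eta M.$$
Draw $P^-$ from $(e,I^-)$ using $(A_j)$. Its exit port $(f,I_0)$ has $\mu(I_0)\ge\eta M$.

Let $q$ be the right endpoint of $e$. By (3), choose $z\in\Gamma\cap\Delta(I_2,\theta)$. Let $g$ be the segment from $q+z$ to $q+2z$, so that $\operatorname{top}(g)\le\operatorname{top}(e)+\eta$. Let $L_1$ be the line through $q$ in direction $\sup I^-$, and let $L_2=q+\mathbb Rz$. Then:

- $R(e,I^-)$ lies strictly left of both lines;
- $R(g,I_1)$ lies strictly right of $L_1$ and strictly left of $L_2$;
- $g$ lies on $L_2$, strictly right of $L_1$;
- $R(g,I^+)$ lies strictly right of $L_2$.

All four sets lie in $R(e,I)$.

Choose subintervals $J\subseteq I_0$ and $J'\subseteq I_1$ that meet $E$ and have length exactly $\eta M$. Note that $1\le\eta M\le M$. By (1) and (2),
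$$\frac{|\Delta(J,\eta)|}{M'}=\frac{\eta^3\ell}{2}\ge C_3,\qquad \frac{w(\Delta(J,\eta))}{(M')^\delta}\ge c\,\eta^{1+\delta}\ell^\delta\ge C_3.$$
The same bounds hold for $J'$. Since $M'$ is a power of two between 1 and $M$, Lemma 8 is available at scale $M'$. Use it to draw $B$ between $(f,J)$ and $(g,J')$, with $Y=\operatorname{top}(e)+K+10\eta$.

This drawing meets $P^-$ only in $f$. Indeed, $R(f,J)$ misses $P^-$ by the definition of type, the set $S$ lies above $P^-$, and $L_1$ separates $P^-$ from $g\cup R(g,J')$.

By convexity, $S$ lies in $R(e,I)$ and to the left of $L_2$. So the drawing of $P^-\circ B$ lies in $e\cup R(e,I)$ and misses $R(g,I^+)$. Its top is at most $Y+3\eta$. The exit port $(g,I^+)$ therefore proves (6). ∎

*Proof of Proposition 5.* We deduce $(A_{j+1})$. Work in a $2M$-frame. Pieces with at most $M$ triangles are covered by $(A_j)$, so let $M<m=|P|\le2M$.

Let $\tau$ be a centroid of the dual tree of $P$. Deleting it leaves components with at most $m/2\le M$ triangles each. Let $\tau'$ be the triangle nearest to $\tau$ on the dual path from the base to the exit. Cutting at these triangles expresses $P$ as
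$$P_0\circ[P_1,P_2]\quad\text{if }\tau=\tau',\qquad P_0\circ\big[\,P_1\circ[P_2,P_3],\ P_4\,\big]\quad\text{otherwise}.$$
Each $P_i$ is a single edge or has a connected dual that avoids $\tau$. Hence $|P_i|\le M$.

Apply Lemma 9 to each $P_i$. Combine the results by the concatenation rule and by the join rule with $b=\eta M$ and $s=\eta$, which (3) permits. The total height is at most $K+19\eta\le K_{j+1}$. The total measure used is at most
$$(K+\eta)m+20\eta M+4\eta M\le(K+25\eta)m=K_{j+1}m.$$
This proves $(A_{j+1})$. ∎

Lemma 7 now holds at every scale. Apply it to $U/N$, with $m\le M<2m$, and multiply the drawing by $N$. This gives the following statement on the integer grid.

**Corollary 10.** There is an integer $C_4=C_4(\delta)$ with the following property. If $m\ge1$, $|U|\ge C_4m$ and $\omega(U)\ge C_4m^\delta$, then the conclusions of Lemma 7(a) and (b) hold for all polygons with at most $m$ triangles, with $\mathbb Z^2$ in place of $\Gamma$.

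*Proof of Theorem 1.* For large $C$, Lemma 3(2) gives an integer point in $U$. This settles $n=1$. For $n\ge2$, extend the graph to a polygon, draw it by Corollary 10 with one vertex at that point, and delete the added edges. The polygon is drawn as an embedded disk or a segment, so all vertices are on the outer face.

For a tree with prescribed cyclic orders, first place its vertices on a circle in preorder. The edges are then noncrossing chords with the prescribed cyclic orders. Add the boundary cycle and triangulate. Drawing this polygon with the correct orientation preserves all the cyclic orders. ∎

## 6. Trees on narrow grids

*Proof of Theorem 2.* We show that, for every integer $h\ge1$, the tree $T$ has a drawing of
$$\text{width }O(h+n/h)\qquad\text{and}\qquad\text{height }O(h+\operatorname{pw}(T)).\tag{7}$$
The theorem follows by assuming $H\le W$, taking $h$ to be a sufficiently small constant fraction of $H$, and then taking $C$ large. We use Corollary 10 with $\delta=1/4$.

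**The skeleton.** Root $T$. Repeatedly mark a lowest vertex whose remaining subtree has more than $h^2$ vertices, and discard that subtree. Then mark the root and all lowest common ancestors of marked vertices. The marked vertices form a *skeleton* tree, in which the parent of a vertex is its nearest marked proper ancestor.

Finally, for each vertex with at least two skeleton children, mark the first vertex after it on the path in $T$ to each of those children. Let $V$ be the resulting set of marked vertices. It has these properties:

- $|V|\le4(1+n/h^2)$, and each component of $T-V$ has at most $h^2$ vertices.
- Each such component is either *pendant*, meaning adjacent to only one marked vertex, or is a *link*, meaning adjacent exactly to the two ends of one skeleton edge.
- The upper end of a link has only one skeleton child.

Group the pendant components at each $v\in V$ into $b_v$ batches. Each batch has at most $2h^2$ vertices, and all but at most one have at least $h^2$. Then $\sum_vb_v\le n/h^2+|V|$.

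Let $s(v)$ be the Strahler number in the skeleton. It is 1 at a leaf. At any other vertex it is the maximum over the children, increased by one if that maximum occurs at least twice. At each nonleaf, choose a *main child* maximizing $s$. Every other child has a smaller Strahler number than its parent.

Let $s$ be the Strahler number of the root. Then $T$ has a complete binary tree with $s$ levels as a minor. That tree has pathwidth $\lceil(s-1)/2\rceil$, and pathwidth is minor-monotone (see [13]). Hence $s\le2\operatorname{pw}(T)+1$.

**The layout.** Put $D=2C_4h$, and place the root at $(0,D+s)$. Recursively, a skeleton vertex $v=(x,y)$ is the top left corner of a box that reaches down to row 0. The box contains the following from left to right, with gaps of one unit.

1. A strip of width $(b_v+1)D$. The $i$th batch at $v$ receives the open triangle with apex $v$ and base $[x+(i-1)D,\ x+iD]\times\{0\}$.
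2. The boxes of the children other than the main child, with these children on row $y-1$.
3. The box of the main child $v'$, if there is one, with $v'=(x',y)$.

If $vv'$ corresponds to a link, then step 2 is empty. In that case, give the link the open triangle with corners $v$, $v'$ and $(x',0)$.

The edges from $v$ to its children lie between rows $y-1$ and $y$, and meet the children's boxes only at their endpoints. These edges and the triangles assigned at $v$ occupy disjoint sets of directions from $v$. Thus the skeleton drawing is planar, and the open triangles are disjoint from it and from one another.

Every $v$ lies on a row $y\ge D+s(v)$. So each assigned triangle has height at least $D$ and a horizontal side of length at least $D$. Its area is at least $D^2/2$ and its lattice width is at least $D$. Corollary 10 therefore applies to it with $m=2h^2$.

A batch together with $v$ is a tree. Extend it to a polygon and draw it in its triangle by part (a).

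A link together with $v$ and $v'$ is a tree in which $v$ and $v'$ are leaves. Choose a preorder that starts at $v$ and ends at $v'$. This extends the tree to a polygon with boundary edge $vv'$, which we draw in its triangle by part (b).

Delete all edges not in $T$. The height is $O(D+s)$, and the width is
$$O\Big(\sum_{v\in V}(b_v+1)D\Big)=O(h+n/h).$$
This proves (7). ∎

## References

1. P. Angelini, E. Colasante, G. Di Battista, F. Frati, M. Patrignani. Monotone drawings of graphs. *J. Graph Algorithms Appl.* 16 (2012).
2. T. Biedl. Small drawings of outerplanar graphs, series-parallel graphs, and other planar graphs. *Discrete Comput. Geom.* 45 (2011).
3. T. Biedl, D. Mondal. On upward drawings of trees on a given grid. *GD 2017*. arXiv:1708.09515.
4. T. M. Chan. Tree drawings revisited. *SoCG 2018*. arXiv:1803.07185.
5. P. Crescenzi, G. Di Battista, A. Piperno. A note on optimal area algorithms for upward drawings of binary trees. *Comput. Geom.* 2 (1992).
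6. G. Di Battista, F. Frati. Small area drawings of outerplanar graphs. *Algorithmica* 54 (2009).
7. G. Di Battista, F. Frati. A survey on small-area planar graph drawing. arXiv:1410.1006.
8. S. Felsner, G. Liotta, S. Wismath. Straight-line drawings on restricted integer grids in two and three dimensions. *J. Graph Algorithms Appl.* 7 (2003).
9. F. Frati, M. Patrignani, V. Roselli. LR-drawings of ordered rooted binary trees and near-linear area drawings of outerplanar graphs. *SODA 2017*. arXiv:1610.02841.
10. A. Garg, A. Rusu. Area-efficient order-preserving planar straight-line drawings of ordered trees. *Int. J. Comput. Geom. Appl.* 13 (2003).
11. A. Garg, A. Rusu. Straight-line drawings of binary trees with linear area and arbitrary aspect ratio. *J. Graph Algorithms Appl.* 8 (2004).
12. D. Kleinbock, G. Margulis. Flows on homogeneous spaces and Diophantine approximation on manifolds. *Ann. of Math.* 148 (1998).
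13. H. L. Bodlaender. A partial $k$-arboretum of graphs with bounded treewidth. *Theoret. Comput. Sci.* 209 (1998).
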